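# Uniform nilsequence approximation of polynomial multiple correlations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a structure theorem for the multiple correlation sequences
$$a(n)=\int f_0\cdot T_1^{P_1(n)}f_1\cdots T_\ell^{P_\ell(n)}f_\ell\,d\mu ,$$
where the $P_i$ are arbitrary integer polynomials and the $T_i$ commute or, more generally, generate a nilpotent group. On every interval, $a$ is within $\varepsilon$ of a nilsequence of bounded complexity outside an exceptional set, whose density may be prescribed as any function of that complexity. The bounds depend neither on the system nor on the interval.

It follows that $a$ is the sum of a uniform limit of nilsequences and a null sequence, which is also null along the primes. This answers the polynomial case of a question of Frantzikinakis. As a combinatorial application, we extend Følner's theorem on difference sets to all polynomial configurations in $\mathbb Z^d$.

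The proof applies a convergence theorem for uncountable groups to an ultraproduct of counterexamples.

## 1. Introduction

A bounded sequence $\nu\colon\mathbb Z^r\to\mathbb C$ is *null* if the averages of $|\nu|$ tend to zero along every Følner sequence. A *nilsequence of degree $s$* is a sequence $F(h(n)\Lambda)$, where $H/\Lambda$ is a filtered nilmanifold of degree $s$ with $H$ connected and simply connected, $h\colon\mathbb Z^r\to H$ is polynomial, and $F$ is continuous. (For the comparison with linear orbits, see [GTZ, Appendix C].) We call a sequence *nil plus null* if it is the sum of a null sequence and a uniform limit of nilsequences of bounded degree.

The basic result is due to Bergelson, Host and Kra [BHK] for linear iterates of an ergodic transformation, and to Leibman [L3] in general.

**Theorem 1.1** (One transformation). *Let $T$ be an invertible measure-preserving transformation of a probability space $(X,\mu)$, let $f_0,\dots,f_\ell\in L^\infty(\mu)$, and let $P_1,\dots,P_\ell\in\mathbb Z[n]$. Then $\int f_0\cdot T^{P_1(n)}f_1\cdots T^{P_\ell(n)}f_\ell\,d\mu$ is nil plus null.*

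We consider two ways of going further. One is to allow several transformations. The other is to ask for a statement on a given finite range of $n$, with bounds that do not depend on the system. In the first direction, Frantzikinakis [F1] obtained an approximate decomposition (see [FH] for several variables).

**Theorem 1.2** (Commuting transformations, approximate form). *Let $T_1,\dots,T_\ell$ commute, and let*
$$a(n)=\int f_0\cdot T_1^{P_1(n)}f_1\cdots T_\ell^{P_\ell(n)}f_\ell\,d\mu .\tag{1.1}$$
*For every $\varepsilon>0$ there is a nilsequence $\psi$ such that $|a-\psi|^2$ has mean at most $\varepsilon$.*

Theorem 1.2 does not say that the approximants converge uniformly. It therefore gives no information near a prescribed point of the nilmanifold, such as the point corresponding to $n=0$, which is the one that matters for recurrence. Frantzikinakis asked whether the exact decomposition of Theorem 1.1 persists for commuting transformations; see [F1] and [F2, Problem 20]. Leng [Len] settled the linear case.

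**Theorem 1.3** (Commuting transformations, linear iterates). *If $P_1(n)=\dots=P_\ell(n)=n$, then* (1.1) *is nil plus null.*

**Remark 1.4.** The exact decomposition is also known for pairwise independent polynomials [FK] and under ergodicity assumptions [DFKS]. See [Sh] for correlations on nilsystems. For one transformation, the null part is null along the primes [Le, TT], and [KLMR] gives an approximate version along the primes for commuting transformations. To our knowledge, the question has remained open for general polynomials.

We work in the following setting. A *filtration of length $D$* on a group $G$ is a chain of subgroups $G=G_0=G_1\supset G_2\supset\cdots$ with $[G_i,G_k]\subset G_{i+k}$ and $G_{D+1}=\{1\}$. For an abelian group $\Gamma$ and a map $g\colon\Gamma\to G$, put $\partial_hg(\gamma)=g(\gamma)^{-1}g(\gamma+h)$. The map $g$ is *polynomial* if all its $i$-fold derivatives take values in $G_i$, for every $i$.

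Suppose that $G$ acts on a probability space $(X,\mu)$ by measure-preserving transformations, and write $gf=f\circ g^{-1}$. A *correlation function of type $(D,\ell)$* on $\Gamma$ is a function
$$a(\gamma)=\int_X\prod_{i=0}^{\ell}g_i(\gamma)f_i\,d\mu ,$$
where the $g_i$ are polynomial and $|f_i|\le1$. If the $T_i$ generate a nilpotent group of class $c$, the $P_i$ have degree at most $d$, and $|f_i|\le 1$, then (1.1) has type $(cd,\ell)$. To see this, let $G_i$ be the $\lceil i/d\rceil$-th term of the lower central series for $i\geq1$.

There are countably many filtered nilmanifolds of degree $s$ up to isomorphism. Fix a list $Y_1,Y_2,\dots$ of them, with Riemannian metrics. A nilsequence has *complexity at most $m$* if it is defined on one of $Y_1,\dots,Y_m$ by a function with $\|F\|_\infty+\operatorname{Lip}(F)\le m$. Write $[N]=\{1,\dots,N\}$. Our main result is the following.

**Theorem 1.5.** *For all $D,\ell\ge1$ there is $s=s(D,\ell)$, with $s(1,\ell)=\ell$, such that the following holds. For all $r\ge1$, $\varepsilon>0$ and $\mathcal F\colon\mathbb N\to(0,\infty)$ there is $M$, depending only on $D,\ell,r,\varepsilon,\mathcal F$, with this property. For every correlation function $a$ of type $(D,\ell)$ on $\mathbb Z^r$ and every $N\ge1$, there are $m\le M$ and a nilsequence $\psi$ of degree $s$ and complexity at most $m$ such that*
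$$\bigl|\{n\in[N]^r\colon|a(n)-\psi(n)|>\varepsilon\}\bigr|\le\frac{N^r}{\mathcal F(m)} .$$

From it we deduce the answer to Frantzikinakis's question, which contains Theorems 1.1–1.3.

**Theorem 1.6.** *Every correlation function $a$ of type $(D,\ell)$ on $\mathbb Z^r$ can be written uniquely as $a=\psi+\nu$, where $\psi$ is a uniform limit of nilsequences of degree $s(D,\ell)$ and $\nu$ is null. If $r=1$, then moreover*
$$\lim_{x\to\infty}\frac1{\pi(x)}\sum_{q\le x,\ q\text{ prime}}|\nu(q)|=0 .$$

**Remark 1.7.** The arithmetic regularity lemma [GT2] leaves an error of size $\varepsilon$ in $L^2$. Such an error can be large on a whole nil-Bohr set of complexity $m$. In Theorem 1.5 the error of size $\varepsilon$ is pointwise. The exceptional set cannot be omitted, since the indicator function of a point is a correlation function of a Bernoulli shift. A much deeper obstruction to uniform approximation is given in [BG].

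**Remark 1.8.** Theorem 1.5 also holds uniformly over all finite abelian groups, with nilspaces in place of nilmanifolds. See Theorem 3.1.

The method comes from the work of Jamneshan and Pan [JP] on uniform syndeticity. They take an ultraproduct of counterexamples and apply a recurrence theorem to the resulting action of an uncountable group. This produces finitely many translates that cover the group, and a finite family of translates can be carried back to the original sequence. We use the same scheme with a convergence theorem in place of the recurrence theorem. It produces finitely many translates that compute a multiple ergodic average, wherever they are placed. The outcome is the following ultralimit statement.

By a *domain* we mean either a box $\Omega=[N]^r$ in $\Gamma=\mathbb Z^r$, or a finite abelian group $\Omega=\Gamma$. Throughout, $p$ is a non-principal ultrafilter on $\mathbb N$.

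**Theorem 1.9.** *Let $\Omega_j\subset\Gamma_j$ be domains which are all boxes in $\mathbb Z^r$ or all finite groups. Let $a_j$ be correlation functions of type $(D,\ell)$ on $\Gamma_j$. For every $\varepsilon>0$ there are $m$ and nilsequences $\psi_j$ on $\Gamma_j$, of degree $s(D,\ell)$ and complexity at most $m$, such that*
$$\lim_{j\to p}\frac{|\{\gamma\in\Omega_j\colon|a_j(\gamma)-\psi_j(\gamma)|>\varepsilon\}|}{|\Omega_j|}=0 .$$

The sated extensions of [JP] are replaced here by one orthogonal projection, onto the span of the averages weighted by nilsequences. These averages are a weighted form of Walsh's reducible functions [W].

### 1.1. Combinatorial application

Følner [Fø] proved that the difference set of a set of positive density contains a Bohr neighbourhood of $0$, up to a set of density zero. A *nil-Bohr$_0$ set of degree $s$* is a set $\{n\colon|\psi(n)-\psi(0)|<\eta\}$, where $\psi$ is a nilsequence of degree $s$ and $\eta>0$. We write $d^*$ for upper Banach density.

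**Corollary 1.10.** *For all $D,\ell\ge1$ and $\delta>0$ there is $c=c(D,\ell,\delta)>0$ with the following property. Let $A\subset\mathbb Z^d$ satisfy $d^*(A)\ge\delta$, and let $P_1,\dots,P_\ell\colon\mathbb Z^r\to\mathbb Z^d$ be polynomials of degree at most $D$ that vanish at $0$. Then*
$$\bigl\{n\in\mathbb Z^r\colon d^*\bigl(A\cap(A-P_1(n))\cap\dots\cap(A-P_\ell(n))\bigr)\ge c\bigr\}$$
*contains a nil-Bohr$_0$ set of degree $s(D,\ell)$, up to a set of upper Banach density zero.*

The proof gives the corresponding statement for measure-preserving actions of nilpotent groups as well.

### 1.2. Discussion

The ultraproduct argument gives no explicit value of $M$. For $D>1$, the degree $s(D,\ell)$ comes from a PET induction, and we make no attempt to optimize it. Theorem 1.6 applies to $n\mapsto a(n^2)$, but our argument does not show that the structured part of this sequence is $\psi(n^2)$.

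## 2. Tools

### 2.1. Polynomial maps and correlation functions

Let $\Gamma$ be any abelian group and $G$ a group with a filtration of length $D$. Let $\mathcal P_k$ be the set of maps $\Gamma\to G$ whose $i$-fold derivatives take values in $G_{i+k}$ for all $i\ge0$. By the Lazard–Leibman theorem ([L2], [GTZ, Appendix B]), each $\mathcal P_k$ is a translation-invariant group under pointwise multiplication. It is normalized by the constant maps, which we identify with $G$. Hence the sets $K_k=\mathcal P_kG$ are groups, and
$$\mathcal P_0=K_0\supset K_1\supset\dots\supset K_D=G,\qquad \partial_hK_k\subset K_{k+1}.\tag{2.1}$$

We consider $L^2(\mu)$-valued functions
$$u(\gamma)=\prod_{i=1}^{\ell}g_i(\gamma)f_i,\qquad g_i\in\mathcal P_0,\quad|f_i|\le1.\tag{2.2}$$
Inner products are linear in the first variable.

Let $\mathcal K_0(D,\ell)$ consist of the constant functions of modulus at most $1$. For $c\ge1$, let $\mathcal K_c(D,\ell)$ consist of the functions $\gamma\mapsto\langle u(\gamma),f\rangle$, with $u$ as in (2.2) on some system and $|f|\le1$, such that
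$$a_h(\gamma):=\langle u(\gamma),u(\gamma+h)\rangle\quad\text{belongs to }\mathcal K_{c-1}(D,2\ell)\text{ for every }h\in\Gamma.\tag{2.3}$$
Taking $u=1$ shows that each class contains $\mathcal K_0$. By induction, the classes increase with $c$.

The next lemma is a form of the PET induction of Bergelson and Leibman, using the reduction step of Walsh [W].

**Lemma 2.1.** *There is $s=s(D,\ell)\ge1$, with $s(1,\ell)=\ell$, such that every correlation function of type $(D,\ell)$ belongs to $\mathcal K_s(D,\ell)$.*

*Proof.* A constant right factor of $g_i$ can be moved into $f_i$, and functions attached to the same map can be multiplied together. So a correlation function $a$ is attached to a set $S\subset K_0/G$ with at most $\ell+1$ elements. If $|S|=1$, then $a$ is constant.

Otherwise, choose a pivot $g\in S$. Then $a=\langle u(\cdot),\overline{f_g}\rangle$, where
$$u(\gamma)=\prod_{g'\in S\setminus\{g\}}(g^{-1}g')(\gamma)f_{g'}.$$
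Apply $g(\gamma)$ to the integrand of $a_h(\gamma)$. This shows that $a_h$ is a correlation function attached to the set $S'$ consisting of the elements $g'\in S\setminus\{g\}$ and their *twins*
$$\gamma\mapsto g(\gamma)\,(g^{-1}g')(\gamma+h).$$
We must choose the pivots so that, for all choices of $h$, a singleton is reached in a bounded number of steps.

Write $g\sim_kg'$ if $g^{-1}g'\in K_k$. The *level* of $g'\ne g$ relative to $g$ is the largest $k<D$ with $g\sim_kg'$. By (2.1), an element of level $k$ is $\sim_{k+1}$-equivalent to its twin. Let $w_k$ be the number of $\sim_{k+1}$-classes containing an element of $S$ of level $k$. Call $(w_0,\dots,w_{D-1})$ the *weight* of $(S,g)$.

Take as the next pivot an element $g_*\in S\setminus\{g\}$ of largest level $k_*$. For $k<k_*$, having level $k$ means the same relative to $g$ and to $g_*$, and the twins create no new classes. So $w_k$ is unchanged for these $k$. The elements of $S'$ that are $\sim_{k_*}$-equivalent to $g_*$ meet exactly $w_{k_*}$ classes of $\sim_{k_*+1}$, and one of these is the class of $g_*$. So $w_{k_*}$ drops by one. The weight therefore decreases lexicographically.

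After $i$ steps the set has at most $2^i(\ell+1)$ elements. The decreasing sequences of weights obeying these bounds form a finitely branching tree without infinite branches. By König's lemma its height is finite, and it depends only on $D$ and $\ell$. If $D=1$, each element equals its twin in $K_0/G$, so $\ell$ steps suffice. ∎

Let $\Omega\subset\Gamma$ be a domain. Extend $b\colon\Omega\to\mathbb C$ by zero, put $\Delta_hb(\gamma)=b(\gamma)\overline{b(\gamma+h)}$, and define
$$\|b\|_{U^k(\Omega)}^{2^k}=\frac1{|\Omega|^{k+1}}\sum_{\gamma,h_1,\dots,h_k\in\Gamma}\Delta_{h_1}\cdots\Delta_{h_k}b(\gamma).$$
Put $\kappa=|\Omega-\Omega|/|\Omega|$. Then $\kappa\le2^r$ for boxes and $\kappa=1$ for finite groups.

**Lemma 2.2.** *Let $b\colon\Omega\to\mathbb C$ be arbitrary. If $a\in\mathcal K_c(D,\ell)$, then $|\mathbb E_\Omega\,ba|\le\kappa\|b\|_{U^{c+1}(\Omega)}$. If $u$ satisfies* (2.3), *then $\|\mathbb E_\Omega\,bu\|_2\le\kappa\|b\|_{U^{c+1}(\Omega)}$.*

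*Proof.* The first claim is clear for $c=0$. For $c\ge1$ it follows from the second. By induction and Hölder's inequality,
$$\|\mathbb E_\Omega\,bu\|_2^2=\frac1{|\Omega|}\sum_{h\in\Omega-\Omega}\mathbb E_\Omega(\Delta_hb\cdot a_h)\le\frac\kappa{|\Omega|}\sum_{h\in\Omega-\Omega}\|\Delta_hb\|_{U^c(\Omega)}\le\kappa^2\|b\|_{U^{c+1}(\Omega)}^2 .\qquad∎$$

A bounded function $v$ from $\Gamma$ to a Hilbert space has *uniform mean* $\mathbb Mv$ if its averages converge in norm to $\mathbb Mv$ along every Følner net. In that case, for each $\varepsilon>0$ there is a finite nonempty set $\Phi\subset\Gamma$ with
$$\sup_{\gamma\in\Gamma}\bigl\|\mathbb E_{h\in\Phi}\,v(\gamma+h)-\mathbb Mv\bigr\|\le\varepsilon.\tag{2.4}$$
Otherwise we could translate the members of a Følner net so that their averages stay away from $\mathbb Mv$.

We use Zorin-Kranich's extension [ZK, Theorem 1.1] of Walsh's theorem [W]. As in [JP], it is essential that $\Gamma$ may be uncountable and $L^2(\mu)$ inseparable.

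**Theorem 2.3.** *For every discrete abelian group $\Gamma$, every function $u$ of the form* (2.2) *has a uniform mean.*

Let $\mathcal C(\Gamma)\subset\ell^\infty(\Gamma)$ be the closed linear span of the correlation functions of all types. Products of correlation functions are correlation functions on product systems. Hence $\mathcal C(\Gamma)$ is a translation-invariant unital $C^*$-algebra.

**Lemma 2.4.** *If $w\in\mathcal C(\Gamma)$ and $u$ is as in* (2.2), *then $wu$ has a uniform mean. In particular, so does $w$.*

*Proof.* Having a uniform mean is preserved by linear combinations, uniform limits and bounded operators. So we may assume that $w(\gamma)=\int_{X'}u'(\gamma)$, with $u'$ of the form (2.2) on a space $X'$. Apply Theorem 2.3 to $u\otimes u'$ on $X\times X'$, and integrate over $X'$. ∎

### 2.2. Nilspaces and inverse theorems

We refer to [Ca] for nilspaces and need only the following facts. The set $Q\subset Y^{\{0,1\}^{s+1}}$ of $(s+1)$-cubes of a compact $s$-step nilspace $Y$ is closed and contains the constant configurations. Each of its elements is determined by the coordinates $\omega\ne0$. Every morphism $\phi\colon\Gamma\to Y$ satisfies
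$$\bigl(\phi(\gamma+\omega\cdot h)\bigr)_{\omega\in\{0,1\}^{s+1}}\in Q\qquad(\gamma\in\Gamma,\ h\in\Gamma^{s+1}).\tag{2.5}$$
Filtered nilmanifolds of degree $s$ are compact $s$-step nilspaces, and polynomial orbits $n\mapsto h(n)\Lambda$ are morphisms.

On a finite abelian group, a *nilsequence of degree $s$* will mean a function $F\circ\phi$, where $\phi$ is a morphism into a compact $s$-step nilspace of finite rank and $F$ is continuous. Complexity is defined as before, from a fixed list of these nilspaces with metrics, as in [CS].

Part (i) of the next lemma follows an idea of Frantzikinakis [F1].

**Lemma 2.5.** *Let $\Gamma$ be any abelian group, and let $\phi\colon\Gamma\to Y$ satisfy* (2.5).

1. *For every $F\in C(Y)$, we have $F\circ\phi\in\mathcal C(\Gamma)$.*
2. *For every idempotent $e\in\beta\Gamma$ and every $\gamma\in\Gamma$, we have $\lim_{h\to e}\phi(\gamma+h)=\phi(\gamma)$.*

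*Proof.* (i) By the Stone–Weierstrass theorem, the function $F(y_0)$ on $Q$ is a uniform limit of finite sums of products $\prod_{\omega\ne0}F_\omega(y_\omega)$. Hence $F(\phi(\gamma))$ is approximated, uniformly in $\gamma$ and $h$, by sums of products $\prod_{\omega\ne0}F_\omega(\phi(\gamma+\omega\cdot h))$.

Apply an invariant mean in $h$, viewed as an invariant probability measure on $\beta(\Gamma^{s+1})$. The factor indexed by $\omega$ is the function $h\mapsto F_\omega(\phi(\omega\cdot h))$, translated by $\gamma$ in one coordinate $i$ with $\omega_i=1$. So the mean of each product is a multiple of a correlation function for the translation action of $\Gamma^{s+1}$.

(ii) Put $y=\lim_{h\to e}\phi(\gamma+h)$, and let $h_{s+1},\dots,h_1$ tend to $e$ successively in (2.5). Since $e$ is idempotent, the limit cube has $y$ at every vertex $\omega\ne0$, and it has $\phi(\gamma)$ at $0$. Comparing with the constant cube gives $y=\phi(\gamma)$. ∎

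**Theorem 2.6** (Inverse theorems). *For $s,r\ge1$ and $\delta>0$ there are $m$ and $c>0$ such that the following holds. Let $\Omega$ be a box in $\mathbb Z^r$ or a finite abelian group. If $|b|\le1$ and $\|b\|_{U^{s+1}(\Omega)}\ge\delta$, then $|\mathbb E_\Omega\,b\overline\psi|\ge c$ for some nilsequence $\psi$ of degree $s$ and complexity at most $m$.*

*Proof.* For finite groups this is [CS, Theorem 1.6], and for $[N]\subset\mathbb Z$ it is [GTZ, Theorem 1.3]. For $r>1$, the homomorphism $L(n)=\sum_in_i(2N)^{i-1}$ is a Freiman isomorphism from $[N]^r$ onto a subset of $[(2N)^r]$ of density $2^{-r}$. It therefore preserves the sum defining the Gowers norm. Apply the case $r=1$ to $b\circ L^{-1}$, extended by zero, and compose the resulting nilsequence with $L$. ∎

### 2.3. Ultraproducts

We write $\prod_{j\to p}A_j$ for the ultraproduct of sets $A_j$, and call its subsets of the form $\prod_{j\to p}B_j$ *internal*. A decreasing sequence of nonempty internal sets has nonempty intersection (countable saturation). A uniformly bounded sequence of functions $b_j\colon A_j\to\mathbb C$ has the *limit function* $b((x_j))=\lim_{j\to p}b_j(x_j)$, and $\sup|b|=\lim_{j\to p}\sup|b_j|$.

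Suppose that groups $G^{(j)}$ with filtrations of length $D$ act on probability spaces $(X_j,\mu_j)$. Their ultraproduct has a filtration of length $D$ and acts on the Loeb space $(X,\mu)$, as in [JP, Section 3]. Ultralimits of polynomial maps are polynomial. The limit functions $f$ of uniformly bounded measurable $f_j$ satisfy $\int f\,d\mu=\lim_{j\to p}\int f_j\,d\mu_j$, and they are dense in $L^2(\mu)$.

## 3. Proof of Theorems 1.5 and 1.6

In this section we assume Theorem 1.9. The following statement contains Theorem 1.5.

**Theorem 3.1.** *For all $D,\ell,r,\varepsilon,\mathcal F$ as in Theorem 1.5 there is $M$ with the following property. Let $\Omega\subset\Gamma$ be a box in $\mathbb Z^r$ or a finite abelian group, and let $a$ be a correlation function of type $(D,\ell)$ on $\Gamma$. Then there are $m\le M$ and a nilsequence $\psi$, of degree $s(D,\ell)$ and complexity at most $m$, such that $|a-\psi|\le\varepsilon$ at all but at most $|\Omega|/\mathcal F(m)$ points of $\Omega$.*

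*Proof.* Otherwise, for one of the two kinds of domain, there is a counterexample $(\Omega_j,a_j)$ to the choice $M=j$ for every $j$. Theorem 1.9 provides $m$ and $\psi_j$ for which the proportion of exceptional points tends to $0$ along $p$. So this proportion is less than $1/\mathcal F(m)$ for some $j\ge m$, which is a contradiction. ∎

Fix a minimal idempotent $e_0\in\beta\mathbb Z^r$. Its members are piecewise syndetic, so null sequences tend to $0$ along $e_0$. Together with Lemma 2.5(ii), this gives
$$\lim_{h\to e_0}(\psi+\nu)(n+h)=\psi(n)\tag{3.1}$$
whenever $\psi$ is a uniform limit of nilsequences and $\nu$ is null.

*Proof of Theorem 1.6.* Uniqueness follows from (3.1). For existence, we first show that for each $\varepsilon>0$ there is a nilsequence $\psi_\varepsilon$ of degree $s=s(D,\ell)$ such that
$$(|a-\psi_\varepsilon|-\varepsilon)_+\ \text{ is null}.\tag{3.2}$$

*Step 1: approximating a limit of translates of $a$.* Let $\theta_N(m)$ be the least possible proportion of $n\in[N]^r$ with $|a(n)-\psi(n)|>\varepsilon$, as $\psi$ ranges over the nilsequences of degree $s$ and complexity at most $m$. Put $\theta(m)=\liminf_N\theta_N(m)$.

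Suppose that $\theta(m)>0$ for all $m$, and apply Theorem 1.5 with $\mathcal F=2/\theta$. Then some $m\le M$ satisfies $\theta_N(m)\le\theta(m)/2$ for infinitely many $N$, which is absurd. So $\theta(m)=0$ for some $m$. Consequently there are arbitrarily large cubes in $\mathbb Z^r$ on each of which $a$ is everywhere within $\varepsilon$ of some nilsequence of complexity at most $m$.

Pass to a subsequence along which the nilmanifold $Y=H/\Lambda$ is fixed and the Lipschitz functions converge uniformly to some $F$. Let $\mathcal O\subset Y^{\mathbb Z^r}$ be the set of polynomial orbits. It is translation-invariant. It is also compact, because the Taylor coefficients of a polynomial map can be brought into a fixed compact set by multiplying on the right by a $\Lambda$-valued polynomial map.

Move the centres of the cubes to the origin and pass to a limit. We obtain a pointwise limit $a'$ of translates of $a$, and an orbit $\phi'\in\mathcal O$, with
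$$|a'-F\circ\phi'|\le\varepsilon\quad\text{on all of }\mathbb Z^r .$$

*Step 2: returning to $a$.* We use distality, as in [HK, Proposition 6.1]. The semigroup $\beta\mathbb Z^r$ acts on $\mathcal O$ by $\mathfrak q\phi=\lim_{h\to\mathfrak q}\phi(\cdot+h)$. By Lemma 2.5(ii), idempotents act as the identity. Each compact left ideal $\beta\mathbb Z^r+\mathfrak q$ contains an idempotent. So these maps form a monoid in which every element has a left inverse, and hence they form a group.

Choose $\mathfrak q$ with $a'=\lim_{h\to\mathfrak q}a(\cdot+h)$, and then $\phi\in\mathcal O$ with $\mathfrak q\phi=\phi'$. Put $\psi_\varepsilon=F\circ\phi$. The function in (3.2) belongs to $\mathcal C(\mathbb Z^r)$ by Lemma 2.5(i), so it has a uniform mean. Its translates converge pointwise to $0$ along $\mathfrak q$. By (2.4), the mean is $0$. This proves (3.2).

*Step 3: uniform convergence.* By (3.2), $|\psi_\varepsilon-\psi_{\varepsilon'}|$ is at most $\varepsilon+\varepsilon'$ plus a null sequence. Taking limits along $e_0$, we get $\|\psi_\varepsilon-\psi_{\varepsilon'}\|_\infty\le\varepsilon+\varepsilon'$. Thus $\psi_\varepsilon$ converges uniformly to some $\psi$ as $\varepsilon\to0$. The sequence $\nu=a-\psi$ lies in $\mathcal C(\mathbb Z^r)$, and $\mathbb M|\nu|\le2\varepsilon$ for every $\varepsilon$. So $\nu$ is null.

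*Step 4: the primes.* Let $r=1$. We follow the comparison argument of [FHK]. Let $W$ be the product of the primes up to $z$. For $t\in[W]$ coprime to $W$, put
$$\vartheta_{W,t}(n)=\frac{\varphi(W)}W\log(Wn+t)\,1_{Wn+t\text{ prime}} .$$
The theorem of Green, Tao and Ziegler ([GT1, Theorem 7.2] and [GTZ]; see also [FHK]) says that for every $k$,
$$\lim_{z\to\infty}\limsup_{N\to\infty}\max_t\|\vartheta_{W,t}-1\|_{U^k([N])}=0 .$$

Given $\eta>0$, choose a finite linear combination $A$ of correlation functions that is uniformly within $\eta$ of $|\nu|$. The substitution $n\mapsto Wn+t$ preserves types. So by Lemmas 2.1 and 2.2 there are $C$ and $k$, independent of $W,t,N$, with
$$\bigl|\mathbb E_{n\in[N]}(\vartheta_{W,t}(n)-1)A(Wn+t)\bigr|\le C\|\vartheta_{W,t}-1\|_{U^k([N])}.$$
The averages of $\vartheta_{W,t}$ tend to $1$, and $\nu(W\cdot+t)$ is null. Therefore, uniformly in $t$,
$$\limsup_{N\to\infty}\mathbb E_{n\in[N]}\vartheta_{W,t}(n)|\nu(Wn+t)|\le2\eta+o_{z\to\infty}(1).$$
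Average over $t$, and let $z\to\infty$ and $\eta\to0$. This gives $\sum_{q\le x}|\nu(q)|\log q=o(x)$, and the claim follows from the prime number theorem. ∎

*Proof of Corollary 1.10.* By Furstenberg's correspondence principle, it is enough to prove the conclusion for
$$a(n)=\mu\bigl(E\cap g_1(n)E\cap\dots\cap g_\ell(n)E\bigr).$$
Here $\mu(E)\ge\delta$, and the $g_i\colon\mathbb Z^r\to G$ are polynomial for a filtration of length $D$, with $g_i(0)=1$.

First let $r=1$. Leibman's theorem [L1] states that $a(k)>0$ for some $k\ge1$. It follows that there are $J$ and $c_0>0$, depending only on $D,\ell,\delta$, such that $\max_{1\le k\le J}a(k)\ge c_0$. Indeed, the ultraproduct of examples with $\max_{1\le k\le j}a_j(k)<1/j$ would contradict that theorem.

For general $r$, apply this to the maps $k\mapsto g_i(kn)$. We get $\max_{1\le k\le J}a(kn)\ge c_0$ for every $n\in\mathbb Z^r$. Write $a=\psi+\nu$ as in Theorem 1.6. By uniqueness, $\psi$ is real. Each $\psi(k\,\cdot)$ is a uniform limit of nilsequences and each $\nu(k\,\cdot)$ is null. Letting $n\to e_0$ and using (3.1), we find $\psi(0)\ge c_0$.

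Choose a nilsequence $\psi'$ of degree $s$ within $c_0/8$ of $\psi$. On the nil-Bohr$_0$ set $\{n\colon|\psi'(n)-\psi'(0)|<c_0/8\}$ we have $\psi\ge5c_0/8$. So $a\ge c_0/2$ there, except on $\{|\nu|>c_0/8\}$, which has upper Banach density zero. ∎

## 4. Proof of Theorem 1.9

Fix the domains $\Omega_j\subset\Gamma_j$, and put $s=s(D,\ell)$.

### 4.1. The limit objects

If $\Omega_j=[N_j]^r$, let $\Gamma\le\prod_{j\to p}\Gamma_j$ consist of the elements represented by sequences with $\gamma_j/N_j$ bounded. Define a homomorphism $\tau\colon\Gamma\to\mathbb R^r$ by $\tau(\gamma)=\lim_{j\to p}\gamma_j/N_j$. For finite groups, let $\Gamma=\prod_{j\to p}\Gamma_j$ and $\tau=0$. In both cases put
$$\Omega=\prod_{j\to p}\Omega_j\subset\Gamma,\qquad\Gamma_0=\ker\tau .$$
The set $\tau(\Omega)$ is either $[0,1]^r$ or finite, so it is compact. Theorem 2.3 will be applied to the group $\Gamma_0$, which is in general uncountable.

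Let $\mathcal B\subset\ell^\infty(\Gamma)$ be the algebra of limit functions. It is the image of a $C^*$-algebra under a $*$-homomorphism, so it is closed. It carries the state
$$\mathbb Eb=\lim_{j\to p}\mathbb E_{\Omega_j}b_j ,$$
which is invariant under translation by $\Gamma_0$. Let $\mathcal N$ be the closed ideal $\{b\in\mathcal B\colon\mathbb E|b|^2=0\}$.

Let $\mathcal W_0$ consist of the limit functions of sequences $F\circ\phi_j$ of nilsequences of degree $s$, where $Y$ and $F\in C(Y)$ do not depend on $j$. Let $\mathcal W$ be its closure. We record three facts.

- **(a)** $\mathcal W_0$ is a unital $*$-algebra, invariant under translation by $\Gamma$. Each of its elements has the form $F\circ\phi$, where $\phi(\gamma)=\lim_{j\to p}\phi_j(\gamma_j)\in Y$. Since $Q$ is closed, $\phi$ satisfies (2.5).
- **(b)** If $\rho$ is continuous on $\tau(\Omega)$, then $\rho\circ\tau$ agrees on $\Omega$ with a $\Gamma_0$-invariant element of $\mathcal W_0$. For boxes, extend $\rho$ continuously to $(\mathbb R/2\mathbb Z)^r$ and use the nilsequences $\rho(n/N_j)$. For finite groups, $\rho\circ\tau$ is constant.
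- **(c)** $\mathcal W+\mathcal N$ is a closed subalgebra of $\mathcal B$, because it is the preimage of the image of the $C^*$-algebra $\mathcal W$ in $\mathcal B/\mathcal N$. The elements of $\mathcal B$ that vanish on $\Omega$ lie in $\mathcal N$. Hence $\mathcal W+\mathcal N$ contains every $b\in\mathcal B$ that can be approximated by its elements uniformly on $\Omega$.

**Proposition 4.1.** *Let $0\le c\le s$ and $\ell'\ge1$. The limit function of any sequence $a_j\in\mathcal K_c(D,\ell')$ belongs to $\mathcal W+\mathcal N$.*

This implies Theorem 1.9. Indeed, by Lemma 2.1 the limit function $a$ of the given sequence can be written as $w+\nu$, with $w\in\mathcal W$ and $\nu\in\mathcal N$. Approximate $w$ within $\varepsilon/2$ by the limit function of $\psi_j=F\circ\phi_j$, where $F$ is Lipschitz. The $\psi_j$ have bounded complexity, and
$$\lim_{j\to p}\mathbb E_{\Omega_j}\bigl(|a_j-\psi_j|-\varepsilon/2\bigr)_+\le\mathbb E|\nu|=0 .$$
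Markov's inequality gives the conclusion.

We prove Proposition 4.1 by induction on $c$, for all $\ell'$ at once. The case $c=0$ is clear. Let $c\ge1$, and write $a_j=\langle u_j(\cdot),f_j\rangle$ as in the definition of $\mathcal K_c(D,\ell')$.

Form the ultraproduct of the underlying systems, and let $\mathcal H$ be the $L^2$-space of the Loeb measure. The $u_j$ define a function $u\colon\Gamma\to\mathcal H$ of the form (2.2), and $a=\langle u(\cdot),f\rangle$ for some $f\in\mathcal H$. Bounded limit functions are dense in $\mathcal H$, so $\langle u(\cdot),f'\rangle\in\mathcal B$ for every $f'\in\mathcal H$. The induction hypothesis gives
$$a_h=\langle u(\cdot),u(\cdot+h)\rangle\in\mathcal W+\mathcal N\qquad\text{for every }h\in\Gamma.\tag{4.1}$$

### 4.2. Finitely many translates

**Lemma 4.2.** *For $w\in\mathcal W_0$ and $\xi\in\Gamma$ there is a vector $v_{w,\xi}\in\mathcal H$ with the following property. For every $\varepsilon>0$ there are a finite set $\Phi\subset\Gamma_0$ and $\eta>0$ such that*
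$$\bigl\|\mathbb E_{h\in\Phi}(wu)(\gamma+h)-v_{w,\xi}\bigr\|\le\varepsilon\qquad\text{whenever }|\tau(\gamma-\xi)|\le\eta .$$

*Proof.* By (a) and Lemma 2.5(i), the function $h\mapsto w(\xi+h)$ belongs to $\mathcal C(\Gamma_0)$. By Lemma 2.4, the function $h\mapsto(wu)(\xi+h)$ has a uniform mean on $\Gamma_0$. Call it $v_{w,\xi}$.

By (2.4) there is a finite $\Phi\subset\Gamma_0$ such that
$$A(\gamma)=\mathbb E_{h\in\Phi}(wu)(\gamma+h)$$
is within $\varepsilon/4$ of $v_{w,\xi}$ for all $\gamma\in\xi+\Gamma_0$. For finite groups $\Gamma_0=\Gamma$, and we are done.

For boxes, put $t(\gamma)=\|A(\xi+\gamma)-A(\xi)\|$. As $\Phi$ is finite, $t$ is the limit function of a sequence $t_j$, and $t\le\varepsilon/2$ on $\Gamma_0$. Consider the decreasing sequence of internal sets
$$I_k=\prod_{j\to p}\{\gamma_j\colon|\gamma_j|<N_j/k,\ t_j(\gamma_j)>3\varepsilon/4\}.$$
A common point of these sets would lie in $\Gamma_0$ and satisfy $t\ge3\varepsilon/4$. So some $I_k$ is empty, by countable saturation. Thus $t(\gamma)\le3\varepsilon/4$ whenever $|\tau(\gamma)|\le1/(2k)$, and we take $\eta=1/(2k)$. ∎

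Let $V\subset\mathcal H$ be the closed linear span of all the vectors $v_{w,\xi}$.

**Lemma 4.3.** *If $f'\in V$, then $\langle u(\cdot),f'\rangle\in\mathcal W+\mathcal N$.*

*Proof.* By (c), we may assume that $f'=v_{w,\xi}$. Given $\varepsilon>0$, take $\Phi$ and $\eta$ from Lemma 4.2. Choose a finite continuous partition of unity on $\tau(\Omega)$ whose members are nonzero and have supports of diameter at most $\eta$. By (b), we regard its members $\rho_k$ as elements of $\mathcal W_0$. Pick $\gamma_k\in\Omega$ with $\rho_k(\gamma_k)>0$, and put
$$h_k=h+\xi-\gamma_k\qquad(h\in\Phi).$$

If $\gamma\in\Omega$ and $\rho_k(\gamma)>0$, then $|\tau(\gamma-\gamma_k)|\le\eta$. Lemma 4.2, applied at the point $\gamma+\xi-\gamma_k$, gives
$$\bigl\|f'-\mathbb E_{h\in\Phi}\,w(\gamma+h_k)\,u(\gamma+h_k)\bigr\|\le\varepsilon .$$
Take the inner product with $u(\gamma)$, which has norm at most $1$, and sum against the partition of unity. For all $\gamma\in\Omega$ we obtain
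$$\Bigl|\langle u(\gamma),f'\rangle-\sum_k\rho_k(\gamma)\,\mathbb E_{h\in\Phi}\,\overline{w(\gamma+h_k)}\,a_{h_k}(\gamma)\Bigr|\le\varepsilon .$$
The finite sum belongs to $\mathcal W+\mathcal N$ by (a) and (4.1). Since $\varepsilon$ is arbitrary, (c) completes the proof. ∎

### 4.3. The orthogonal complement

**Lemma 4.4.** *If $f'\perp V$, then $b=\langle u(\cdot),f'\rangle$ belongs to $\mathcal N$.*

*Proof.* We first show that
$$\mathbb E(wb)=0\qquad\text{for all }w\in\mathcal W_0.\tag{4.2}$$
Fix $\varepsilon>0$. By Lemma 4.2, each point of $\tau(\Omega)$ has a neighbourhood $O$ and a finite set $\Phi\subset\Gamma_0$ such that
$$|\mathbb E_{h\in\Phi}(wb)(\gamma+h)|\le\varepsilon\|f'\|\qquad\text{whenever }\tau(\gamma)\in O .$$
Take a finite subcover $O_k$, with associated sets $\Phi_k$, and a continuous partition of unity $\rho_k$ subordinate to it. Regard the $\rho_k$ as elements of $\mathcal W_0$, by (b). Both $\mathbb E$ and the $\rho_k$ are $\Gamma_0$-invariant. Therefore
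$$|\mathbb E(wb)|=\Bigl|\sum_k\mathbb E\bigl(\rho_k\,\mathbb E_{h\in\Phi_k}(wb)(\cdot+h)\bigr)\Bigr|\le\varepsilon\|f'\| .$$
This proves (4.2).

Now suppose that $\mathbb E|b|^2>0$, and let $b$ be the limit function of a bounded sequence $b_j$. Choose a bounded limit function $f''$ on the Loeb space so close to $f'$ in $\mathcal H$ that
$$\mathbb E\bigl(\overline b\,\langle u(\cdot),f''\rangle\bigr)\ne0 .$$
By the Cauchy–Schwarz inequality, $\lim_{j\to p}\|\mathbb E_{\Omega_j}\overline{b_j}\,u_j\|_2>0$. Since $c\le s$, each $u_j$ satisfies (2.3) with $s$ in place of $c$. Lemma 2.2 therefore gives
$$\lim_{j\to p}\|b_j\|_{U^{s+1}(\Omega_j)}>0 .$$

By Theorem 2.6, for a set of $j$ belonging to $p$ there are nilsequences $F_j\circ\phi_j$, of degree $s$ and bounded complexity, whose correlations with $b_j$ on $\Omega_j$ are bounded away from $0$. After shrinking this set within $p$, they are all defined on the same space $Y$. By the Arzelà–Ascoli theorem, the $F_j$ converge uniformly along $p$ to some $F\in C(Y)$. The limit function $w$ of $\overline F\circ\phi_j$ then lies in $\mathcal W_0$ and satisfies $\mathbb E(wb)\ne0$. This contradicts (4.2). ∎

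Finally, write $f=f_V+f^\perp$, with $f_V\in V$ and $f^\perp\perp V$. By Lemmas 4.3 and 4.4,
$$a=\langle u(\cdot),f_V\rangle+\langle u(\cdot),f^\perp\rangle\in\mathcal W+\mathcal N .$$
This completes the induction, and with it the proofs of Proposition 4.1 and Theorem 1.9. ∎
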